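\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[hmargin=2cm,vmargin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bK}{\mathbb K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\rd}{\mathrm d}
\newcommand{\rE}{\mathrm E}
\newcommand{\rP}{\mathrm P}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Err}{Err}

\begin{document}

\title{Diffusive shock acceleration in an aperiodic Lorentz gas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
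We study a finite horizon Lorentz gas on a cylinder whose scatterers stream through a shock: they arrive with one velocity and leave, more densely packed, with a smaller one. The particle obeys the laws of mechanics, and the configuration can be aperiodic, for instance random and quenched. We prove that the shock produces a power law. For a fast particle, the ratio of the final speed to the initial one is asymptotically Pareto distributed with exponent $2/(r-1)$, where $r$ is the factor by which the free area is compressed. An initially Maxwellian gas develops a tail with the same exponent, cut off at time $T$ at speeds $T^{1+o(1)}$. The exponent depends on nothing but $r$. This is the law of first-order Fermi acceleration, derived here from deterministic dynamics at a fixed density of scatterers.
\end{abstract}

\maketitle

\section{Introduction}

In a Lorentz gas, a point particle flies freely among convex scatterers and is reflected elastically by them. If the scatterers are periodically placed and at rest, and the free path is bounded, then the particle diffuses~\cite{BS}, and a detailed statistical theory is available~\cite{CM}. Stenlund~\cite{St} went beyond this setting by proving an almost sure invariance principle for a billiard on the torus whose scatterers are relocated at random between collisions. He names two features that his model leaves out. The particle does not come back to disorder it has already seen, as it does in an aperiodic gas, and the relocations do not arise from a physical flow. In particular, the scatterers do no work on the particle. Here we keep both features, and take up the question for which moving scatterers were brought into physics: which distribution of energies do they produce?

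Fermi~\cite{Fe} proposed collisions with moving magnetic clouds as the source of the power law spectrum of cosmic rays. In the form of his idea that prevails today~\cite{Kr,ALS,Be,BO,Dr}, the scatterers are carried by a gas through a shock wave. A particle that diffuses back and forth across the shock sees them converge, and gains energy until it is swept away. In dimension $d$, the fraction of particles with momentum above $V$ is predicted to be proportional to $V^{-d/(r-1)}$, where $r$ is the compression ratio. No other property of the medium enters the exponent. The mechanism is known as diffusive shock acceleration, or first-order Fermi acceleration. Its derivations start from a diffusion equation or from random scattering. We derive the law, for $d=2$, from the equations of motion, and we know of no earlier derivation of this kind.

Consider, then, an infinite cylinder containing convex scatterers which move from left to right. Far to the left they move rigidly with speed $u_-$, and far to the right with speed $u_+<u_-$. In between, in a zone of bounded length called the shock, they may move and deform in any smooth way that preserves their areas and keeps the free path bounded from above and below. No part of the configuration has to be periodic along the cylinder. The only randomness in our theorems is that of the initial condition of the particle.

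Rigorous work on billiards with moving walls has followed other lines. Loss of memory is known for sequences of tables that leave the speed unchanged~\cite{SYZ,DL1}. When energy is exchanged, accelerating orbits were constructed in~\cite{GT}, and sets of orbits of positive measure have been studied in piecewise smooth models~\cite{DD,KZ}; see also the survey~\cite{GRT}. Closer to us in technique are the papers of Chernov and Dolgopyat~\cite{CD1,CD2}, in which the speed is a slow variable of a dispersing billiard. For scatterers at rest, local perturbations of a periodic gas are treated in~\cite{DSV}, and exit problems for periodic tubes in~\cite{DN}. Ergodic properties of aperiodic gases are studied in~\cite{Le,CLS,CL}, and the survey~\cite{DL2} discusses the problem of their diffusion. We need quantitative estimates for arbitrary aperiodic tubes, and prove them below. The one deep result on billiards that we import is the local ergodic theorem.

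\bigskip
\noindent{\bf How the paper is organized.}
Section~\ref{sec:model} defines the model, and Section~\ref{sec:results} states the theorems and explains the exponent. Section~\ref{sec:prelim} collects the billiard tools. In Section~\ref{sec:proof} we first solve the exit problem for tables at rest, and then follow the particle from one visit to the shock to the next.

\section{Mathematical description of the model}\label{sec:model}

\subsection{Tables}
We work on the cylinder $\bR\times(\bR/\bZ)$ and lift it to the plane for local considerations. Write $e(\theta)=(\cos\theta,\sin\theta)$. A \emph{table} is a sequence $Q=(B_i)_{i\in\bZ}$ of strictly convex scatterers. Let $\gamma_i(\theta)$ be the point of $\partial B_i$ with outer normal $e(\theta)$, let $\kappa=1/|\gamma_i'|$ be the curvature, and let $x_i$ be the abscissa of $\gamma_i(0)$. Fix any constant $K\geq1$, and denote by $\bK$ the set of tables with the following properties.
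\begin{enumerate}
\item[(i)] The first three derivatives of $\gamma_i$ are bounded by $K$ and $K$-Lipschitz, and $\kappa\leq K$.
\item[(ii)] Distinct lifted scatterers are at least $\tau_*=1/K$ apart, and every segment of length $K$ has a point at depth at least $\tau_*$ inside a scatterer.
\item[(iii)] $(j-i)/K-K\leq x_j-x_i\leq K(j-i)$ whenever $i<j$.
\end{enumerate}
Modulo horizontal translations, $\bK$ is compact for the $C^3$ convergence of each $\gamma_i$. The shift of the labels is denoted by $\sigma$.

\subsection{The shock}
The scatterers move in a prescribed way, with boundaries $\gamma_i(\theta,t)$, $t\in\bR$.

\medskip
\noindent{\bf(A1)} {\it The table $Q(t)$ belongs to $\bK$ for all $t$. The derivatives of $\partial_t\gamma_i$ of orders $0$ to $3$ in $(\theta,t)$ are bounded by $K$. The area of each $B_i(t)$ is constant.}

\medskip
\noindent{\bf(A2)} {\it There are $u_->u_+>0$ such that $\partial_t\gamma_i=(u_\pm,0)$ whenever $\pm x_i(t)\geq K$.}
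\medskip

By (iii), every scatterer starts upstream and ends downstream. Its final position in the frame moving with speed $u_+$ defines the \emph{downstream table} $Q^+\in\bK$. The upstream table $Q^-$ is defined similarly. Let $k(t)$ be the least label such that $x_i(t)\geq K$ for all $i\geq k(t)$, and shift the labels so that $k(0)=0$. The function $k(t)$ is nonincreasing, and the scatterer $k(t)$ has abscissa $-u_\pm t+O(1)$ in $Q^\pm$.

The last assumption says that local patterns have frequencies in $Q^+$. Nothing of the kind is required upstream or inside the shock.

\medskip
\noindent{\bf(A3)} {\it For each continuous, translation invariant $G:\bK\to\bR$ there is a number $\bar G$ such that, for every $p$,
\[
\max_{|j|\leq n^p}\Bigl|\frac1n\sum_{i=j}^{j+n-1}G(\sigma^iQ^+)-\bar G\Bigr|\longrightarrow0\qquad(n\to\infty).
\]}

This holds for periodic and uniquely ergodic tables. By Hoeffding's inequality, it also holds for almost every table with i.i.d.\ disorder. It implies that $Q^+$ has a well-defined free area per unit length, $A>0$. Free area leaves the shock at the rate $u_+A$. Since the scatterers keep their areas, it enters at the rate $u_+A+u_--u_+$. The \emph{compression ratio} is therefore
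\[
r=1+\frac{u_--u_+}{u_+A},\qquad\text{and we put}\qquad \alpha=\frac{2}{r-1}=\frac{2u_+A}{u_--u_+}.
\]

For an example, take a periodic array of disks with finite horizon, and displace the disks once and for all by small i.i.d.\ amounts. Let the disk with center $(x,y)$ move along $t\mapsto(X(x+t),y)$, where $X'$ decreases smoothly from $u_-$ to $u_+$ on a bounded interval and stays close to $1$. Using rounded hexagons that nearly tile the cylinder instead of disks, one obtains every value $r>1$.

\subsection{The billiard maps}
The particle has position $q$, velocity $\mathbf p$ and speed $v=|\mathbf p|$. It is reflected elastically in the rest frame of the boundary point it hits. We disregard the null set of orbits that have a grazing collision or infinitely many collisions in a finite time.

A collision is described by the label $i$, the normal angle $\theta$, the time $t$ and the outgoing velocity $ve(\omega)$. Put $\varphi=\omega-\theta$, and let $u=\partial_t\gamma_i\cdot e(\theta)$ be the normal velocity of the boundary. The flow preserves $\rd q\,\rd\mathbf p$, so the collision map $F$ preserves the flux
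\begin{equation}\label{eq:flux}
(v\cos\varphi-u)\,\kappa^{-1}\,\rd\theta\,\rd\omega\;v\,\rd v\,\rd t .
\end{equation}
A table at rest defines a \emph{static} map, also denoted by $F$, on the space $\cM=\coprod_i\cM_i$ of triples $(i,\omega,\theta)$ with $|\varphi|\leq\pi/2$. It preserves the infinite measure $\rd\mu=\kappa^{-1}\cos\varphi\,\rd\theta\,\rd\omega$, and it is reversed by the involution $\iota:\varphi\mapsto-\varphi$. We write $\mu_i=\mu|_{\cM_i}$. The label of the $n$th collision is $i_n$, and $|i_{n+1}-i_n|\leq K_1$ for a constant $K_1\geq1$.

\section{Main results}\label{sec:results}

We say that the particle \emph{escapes} if from some time on it hits only downstream scatterers. Its speed in the downstream frame is then eventually equal to a constant $v_\infty$.

\begin{thm}\label{thm:pareto}
Assume {\bf(A1)}--{\bf(A3)}. Let the particle leave $B_0$ at time $0$ with speed $V$, the pair $(\theta,\varphi)$ having a fixed absolutely continuous distribution. Then, for every $s\geq1$,
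\[
\lim_{V\to\infty}\rP(\text{the particle escapes and }v_\infty>sV)=s^{-\alpha}.
\]
\end{thm}

In the second theorem the shock acts on a thermal gas of noninteracting particles. Fill the free part of the cylinder at time $0$ with the density $e^{-|\mathbf p|^2}$, and let
\[
\cN(T,V)=\int 1\{v(0)\leq V/2,\ v(T)>V\}\,e^{-|\mathbf p|^2}\,\rd q\,\rd\mathbf p
\]
be the mass that has been accelerated beyond $V$ at time $T$.

\begin{thm}\label{thm:spectrum}
Assume {\bf(A1)}--{\bf(A3)}. As $T\to\infty$:
\begin{enumerate}
\item If $0<\beta<1$ and $V=T^\beta$, then $\cN(T,V)=T\,V^{-\alpha+o(1)}$.
\item If $\beta>1$, then $\cN(T,T^\beta)$ decays faster than any power of $T$.
\end{enumerate}
\end{thm}

The factor $T$ is the order of the mass brought to the shock by the flow. The density of the scatterers, their speeds and the width of the shock are all fixed, and none of them has to be small.

\begin{remark}
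The width of the cylinder is arbitrary relative to the size of the scatterers. The theorems thus cover planar gases that are periodic along the shock, with any period. We do not treat disorder that is aperiodic in both directions, nor higher dimensions.
\end{remark}

The exponent comes from a balance due to Bell~\cite{Be}. Suppose that, during some period, the collisions near the shock have expected occupation measure $\Gamma\mu$. The mean gain of speed is then $\pi(u_--u_+)\Gamma$. The particle spends the time $2\pi\Gamma/v$ per unit of free area, and free area is carried away at the rate $u_+A$. It should therefore escape with probability $2\pi u_+A\Gamma/v$. The unknown $\Gamma$ cancels in the ratio, which gives $\rd\rP/\rP=-\alpha\,\rd v/v$.

The main difficulty is to justify this picture. Near the shock a fast particle sees an aperiodic table almost at rest, and revisits it many times. We show that \emph{every} table in $\bK$ behaves like a chain of resistors: exit probabilities and Green functions are given by the classical formulas, up to logarithmic errors (Proposition~\ref{prop:ohm}). This follows from an energy estimate which uses the invariance of $\mu$ in place of periodicity. The role of the invariant measure is modeled on the theory of doubly stochastic random walks~\cite{KT}, and the localization of the energy on Saint-Venant's principle in elasticity.

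\section{Preliminaries}\label{sec:prelim}

Constants $C,c>0$ depend only on $K$ and $u_\pm$, unless indicated otherwise. We use the standard pairs of~\cite{CD1}, with densities of bounded variation as in~\cite{LY}. Describing a collision by the incoming and outgoing directions, as in~\cite{BM}, makes all formulas smooth up to grazing.

\subsection{Standard curves}
Along a ray traversed at high speed, the distance to a nearby moving scatterer has a positive second derivative at every critical point. A fast particle therefore cannot hit the same lifted scatterer twice in a row, and we may define $F$ by ignoring the scatterer of departure. Put
\[
h=\kappa^{-1}\cos\varphi,\qquad \hat h=h+\tau_* .
\]
We use this definition of $F$ on the slightly enlarged space $h\geq-\tau_*/10$, on which $|h|\leq\hat h$.

Mark the next collision, with the lifted scatterer $j$, by the subscript $1$, and let $\tau$ be the length of the flight. Then $t_1=t+\tau/v$ and
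\[
\gamma_j(\theta_1,t_1)-\gamma_i(\theta,t)=\tau e(\omega),\qquad
v_1e(\omega_1)=ve(\omega)-2\bigl(v\cos(\omega-\theta_1)-u_1\bigr)e(\theta_1).
\]
Regard $\omega,\theta,\omega_1,t$ and $1/v$ as independent variables, with $1/v$ small. By the implicit function theorem, the second equation and the component of the first along $e(\omega)$ determine $\tau$, $\theta_1$ and $U=v_1-v$. The remaining equation reads $\Psi=0$, where $\Psi=(\gamma_j-\gamma_i)\cdot e(\omega+\pi/2)$. These four functions have uniformly bounded $C^2$ norms. At $1/v=0$ they describe the static map of $Q(t)$, and
\begin{equation}\label{eq:static}
\theta_1=\tfrac12(\omega+\omega_1-\pi),\quad U=2u_1\cos\varphi_1,\quad
-2\,\rd\Psi=(2\tau+h_1)\,\rd\omega+2h\,\rd\theta+h_1\,\rd\omega_1 .
\end{equation}

A \emph{standard curve} is a $C^{1,1}$ graph $\omega\mapsto(\theta,t,v)$ on one scatterer, over an interval of length at most $\ell_0$, with $v\geq v_*$ and
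\begin{equation}\label{eq:standard}
0\leq\dot\theta\leq1,\qquad \hat h|\ddot\theta|\leq C_2,\qquad |v\dot t|,|\dot v|\leq C_1,\qquad |v\ddot t|,|\ddot v|\leq C_3 .
\end{equation}
For static maps we omit $t$ and $v$. The \emph{time} and \emph{speed} of a curve are the values at its midpoint.

\begin{lem}\label{lem:curves}
The constants can be chosen so that the following holds for some $\lambda<1$. Let $W$ be a standard curve over $D$. The sets $D_j\subset D$ on which the next collision is with $j$ are intervals, and their number is bounded. The image of each part is a graph over an interval $\Omega_j$. It satisfies \eqref{eq:standard} with uniform room to spare, and $\dot\theta_1\leq2/3$. The inverse map $\omega=\psi_j(\omega_1)$ satisfies
\[
|\dot\psi_j|\leq\lambda,\qquad|\ddot\psi_j|\leq C,\qquad|\Omega_j|\leq C\sqrt{\ell_0},
\]
and $|\dot\psi_j|\leq C\sqrt{\ell_0}$ for all but at most one $j$. Here $C$ and $\lambda$ do not depend on $\ell_0$.
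\end{lem}

\begin{proof}
Along $W$, the first two derivatives of $t$ and $1/v$ are $O(1/v)$. Put $\Delta=2\tau+h_1+2h\dot\theta$, so that $\Delta\geq\hat h_1+\tau_*/2$. By \eqref{eq:static}, up to errors $O(1/v)$, the function $\Psi$ decreases along $W$ at the rate $\Delta/2$, and
\begin{equation}\label{eq:slopes}
\dot\psi=-\frac{h_1}{\Delta},\qquad
\dot\theta_1=\frac{1+\dot\psi}2=\frac{\tau+h\dot\theta}{\Delta},\qquad
2\ddot\theta_1=\ddot\psi=-\frac{2h\ddot\theta\,\dot\psi^2}{\Delta}+O(1).
\end{equation}
Since $\hat h_1/\Delta$ is bounded away from $1$, we get $|\dot\psi|\leq\lambda$, $c\leq\dot\theta_1\leq2/3$ and $\hat h_1|\ddot\theta_1|\leq\lambda C_2+C$. Likewise, $t_1=t+\tau/v$ and $v_1=v+U$ give the last two bounds of \eqref{eq:standard} with constants $\lambda C_1+C$ and $\lambda C_3+C(C_1,C_2)$. This fixes $C_1,C_2,C_3$. We then take $\ell_0$ small and $v_*$ large.

The rays from $W$ stay within $O(\ell_0)$ of one segment of bounded length. The scatterers they meet are convex and $\tau_*$ apart, so they are ordered along this segment. Let $E_j\supset D_j$ be the set of rays that would hit $j$ if the other scatterers were removed. It is the set where $0$ lies between the extreme values of $\Psi$ as a function of $\omega_1$. It is therefore an interval, whose endpoints inside $D$ are tangencies. Since $\dot\varphi_1\geq1/3$ and $|\dot\psi|\geq c\cos\varphi_1-O(1/v)$, its image has length $O(\sqrt{\ell_0})$. Hence $E_j$ has at most one tangency and contains an endpoint of $D$. If $E_j\neq D$, then $|\dot\psi|=O(\sqrt{\ell_0})$ on it. Finally, $D_j$ is $E_j$ minus the preceding sets $E_{j'}$. So it is an interval, and among the $j$ with $E_j=D$ only the first can be hit.
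\end{proof}

\subsection{Standard pairs}
A \emph{pair} $\nu$ is a measure $\rho\,\rd\omega$ on a standard curve, where $\rho\geq0$, extended by zero, has finite variation $Z(\nu)=\var\rho$. Note that $\sup\rho\leq Z(\nu)$, and that restricting $\rho$ to an interval does not increase $Z$. A \emph{family} is a measurable superposition of pairs. Its mass $|\nu|$ and its $Z(\nu)$ are obtained by integration. For instance, the curves $\theta=\mathrm{const}$ make $\mu_i$ a family with $Z\leq C$.

\begin{lem}\label{lem:growth}
There is $\vartheta<1$ such that the image of a family is a family with $Z(F\nu)\leq\vartheta Z(\nu)+C|\nu|$, as long as the speeds stay above $v_*$.
\end{lem}

\begin{proof}
The image densities are $\rho_j=(\rho\circ\psi_j)|\dot\psi_j|1_{\Omega_j}$, and $\var\rho_j\leq\sup|\dot\psi_j|\var\rho+C|\Omega_j|\sup\rho$. By Lemma~\ref{lem:curves}, the sum is at most $(\lambda+C\sqrt{\ell_0})\var\rho$. To restore the bound on the length, divide $\Omega_j$ into windows of length $\ell_0/2$, and cut in each full window at a point where $\rho_j$ is at most its average. This adds at most $4|\nu|/\ell_0$.
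\end{proof}

Following the piece that contains the orbit, we obtain a Markov chain of probability pairs $\nu_n$. Given its history, the $n$th collision has law $\nu_n$. Writing $Z_n=Z(\nu_n)$, the conditional expectation of $Z_{n+1}$ is at most $\vartheta Z_n+C$. Consequently, if $\chi_n\geq0$ is adapted and $\chi_{n+1}\leq\vartheta^{-1/2}\chi_n$, then
\begin{equation}\label{eq:weights}
\rE[\chi_{n+1}Z_{n+1}]\leq\vartheta^{1/2}\,\rE[\chi_nZ_n]+C\,\rE\chi_n .
\end{equation}
Summing this with $\chi_n=1\{n\leq n_*\}$ gives, for every stopping time $n_*$,
\begin{equation}\label{eq:stop}
\rE Z_{n_*}\leq C\,(\rE Z_0+\rE n_*).
\end{equation}

\subsection{Comparison of nearby curves}
Let $W$ and $\tilde W$ be standard curves over the same interval, on the same scatterer. We evolve $\tilde W$ by the static map of a table $Q$. We evolve $W$ either by the same map, and then put $\ve=0$, or by the true map, and then assume that $Q=Q(t_*)$ and $|t-t_*|+1/v\leq\ve$ on $W$. Let
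\[
d_0=\sup\hat h|\theta-\tilde\theta|,\qquad d_1=\sup\hat h|\dot\theta-\dot{\tilde\theta}|,\qquad d=d_0+c_0d_1,
\]
where $c_0$ is a small constant. We increase $\lambda<1$ slightly.

\begin{lem}\label{lem:compare}
Suppose $d_0,\ve\leq\ell_0$. Over $\Omega_j\cap\tilde\Omega_j$ we have $\|\psi_j-\tilde\psi_j\|_{C^1}\leq C(d+\ve)$, and the image curves are at distance at most $\lambda d+C\ve$. If both curves carry the density $\rho$, then
\[
\sum_j\|\rho_j-\tilde\rho_j\|_1\leq C(d+\ve)\var\rho .
\]
\end{lem}

\begin{proof}
Subtracting the two equations $\Psi=0$ at a common $\omega_1$ gives
\[
(\Delta+O(\ell_0))(\psi-\tilde\psi)=-2(h+O(\ell_0))(\theta-\tilde\theta)+O(\ve),
\]
with an intermediate value of $\dot\theta$ in $\Delta$. Since $\theta_1-\tilde\theta_1=\frac12(\psi-\tilde\psi)+O(\ve)$, the new value of $d_0$ is at most $\lambda d_0+C\ve$. By \eqref{eq:slopes} and the bound on $\ddot\theta$,
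\[
\dot\theta_1-\dot{\tilde\theta}_1=\frac{hh_1}{\Delta\tilde\Delta}(\dot\theta-\dot{\tilde\theta})+O(d_0+\ve).
\]
So the new value of $d_1$ is at most $\lambda d_1+C(d_0+\ve)$. This proves the first two claims.

On $\Omega_j\cap\tilde\Omega_j$ the bound on the densities follows, because the oscillation of $\rho$ over $[\omega-\delta,\omega+\delta]$ has integral at most $2\delta\var\rho$. By the monotonicity of $\Psi$, the endpoints of $D_j$ and $\tilde D_j$ differ by $O(d+\ve)$. Suppose $\psi_j(\omega_1)$ is at distance $\delta\geq C'(d+\ve)$ from these endpoints, with $C'$ large. Then the equation for $\tilde W$ has a solution in $\tilde D_j$ with the same $\omega_1$. Since $|\partial_{\omega_1}\Psi|\geq c\sqrt\delta$, this solution too is an entry point into $B_j$, not an exit point. Thus $\Omega_j\setminus\tilde\Omega_j$ carries mass $O(d+\ve)\sup\rho$, and the same holds for $\tilde\Omega_j\setminus\Omega_j$.
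\end{proof}

\begin{cor}\label{cor:couple}
Let $\nu,\tilde\nu$ be probability pairs with the same density on $W,\tilde W$. Suppose that $d$ and $\ve$ are small, and that the condition defining $\ve$ holds for $n$ steps. There is a coupling under which, with probability at least $1-C(d+n\ve)Z(\nu)$, the orbits hit the same scatterers and are $C(\lambda^md+\ve)$-close at every step $m\leq n$. If $\ve=0$, one may take $n=\infty$.
\end{cor}

\begin{proof}
At each step, restrict the image curves to the common intervals, give both the density that comes from $\nu$, and cut them at the same points. The resulting paired families have $Z\leq CZ(\nu)$ and distance at most $\lambda^md+C\ve$. By Lemma~\ref{lem:compare}, step $m$ alters the two measures by $O(\lambda^md+\ve)Z(\nu)$ in total variation. Match the points with the same final direction $\omega_n$. Closeness at earlier steps follows from $|\dot\psi_j|\leq\lambda$ and the bound on $\psi_j-\tilde\psi_j$. For $n=\infty$, take a weak limit of the couplings.
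\end{proof}

\subsection{Irreducibility of static tables}
We use the following form of the local ergodic theorem~\cite[Sections 3 and 4]{Le}. It holds for planar Lorentz gases whose curvatures and free paths are bounded from above and below, and hence for the lifts of our tables.

\medskip
\noindent{\bf(LE)} {\it Almost every point has local stable and unstable manifolds. A measurable function which, on a set of full measure, is constant along both is almost everywhere constant on each $\cM_i$.}
\medskip

Recurrence is a standing assumption in~\cite{Le}, but it is not used in the proof of {\bf(LE)}.

For $a<b$, let $\Phi(a,b)$ be the $\mu$-measure of the points with $i_0\leq a$ whose forward orbit reaches $\{i\geq b\}$ before it returns to $\{i\leq a\}$. By time reversal, exchanging the two sides gives the same number. The flux $\Phi$ decreases when the interval is enlarged. It depends only on the scatterers with labels within a bounded distance of $[a,b]$. It is continuous in $Q$, because almost every orbit that enters a set of finite measure leaves it again.

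\begin{lem}\label{lem:ergodic}
The static map of every $Q\in\bK$ is conservative and ergodic.
\end{lem}

\begin{proof}
We reduce to stationary tubes, and then argue as in~\cite{CLS}. Suppose that $\Phi(a,\infty)>0$ for some $a$. By monotonicity and continuity, $\Phi(0,\infty)>0$ for every limit point of $\sigma^nQ$, $n\to\infty$. Choose a shift invariant probability $\mathbb P$ on the set of these limit points. The map $(Q',z)\mapsto(\sigma^{i_1}Q',Fz)$, $z\in\cM_0$, preserves the finite measure $\mathbb P\otimes\mu_0$. So the limits of $i_n/n$ as $n\to\pm\infty$ exist and agree almost everywhere. By {\bf(LE)} they do not depend on $z$, and by time reversal they vanish.

However, the set where $i_n>i_0$ for all $n\geq1$ has positive measure. A positive measure of orbits visit this set with positive frequency, and for them $\lim i_n/n>0$. This is a contradiction. Hence $\Phi(a,\infty)=0$, and similarly $\Phi(-\infty,b)=0$.

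It follows that almost no orbit tends to infinity, so $F$ is conservative. By Hopf's argument and {\bf(LE)}, the first return map to each $\cM_i$ is ergodic. Any two scatterers are joined by a chain of free flights, so $F$ is ergodic.
\end{proof}

\begin{lem}\label{lem:doeblin}
Given $Z_0,K',\delta>0$, there are $n$ and $M$ with the following property. Let $Q\in\bK$, and let $\nu,\nu'$ be probability pairs with $Z\leq Z_0$ whose labels differ by at most $K'$. Call $w\geq0$ admissible for $\nu$ if $\nu(w)=1$ and $\sup w+\var w\leq M$.
\begin{enumerate}
\item[(a)] For some admissible $w,w'$ and some $m,m'\leq n$, the measures $F^m(w\nu)$ and $F^{m'}(w'\nu')$ are pairs with a common density $\rho$, at a distance $d$ with $\sqrt d\,\var\rho\leq\delta$.
\item[(b)] For each of the two directions there is an admissible $w$ such that, within $n$ steps, all orbits of $w\nu$ move by at least $K'$ labels in that direction.
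\end{enumerate}
\end{lem}

\begin{proof}
First fix $Q$ and two standard curves $W,W'$. Call $z\in W$ typical if, for all large $m$, the piece containing $F^mz$ extends by $m^{-2}$ on both sides of it. By Lemma~\ref{lem:growth} and the Borel--Cantelli lemma, almost every $z\in W$ is typical. Consider the set of points of $\cM$ whose orbits are exponentially asymptotic, up to a shift of time, to that of a typical point of $W$. This set is invariant. It has positive measure, by Corollary~\ref{cor:couple} applied to small translates in $\theta$ of a piece of $FW$. By Lemma~\ref{lem:ergodic} it has full measure.

Thus some typical $z\in W$ and $z'\in W'$ have exponentially asymptotic orbits. After aligning their times, restrict both pieces to the interval of length $m^{-2}$ centered at $\omega(F^mz)$. For large $m$, both inverse branches map each of these intervals into the preceding one. By Lemma~\ref{lem:compare}, the distance between the pieces is $O(\lambda^m)$. With the uniform density, $\sqrt d\var\rho=O(m^2\lambda^{m/2})$, which is less than $\delta$ for large $m$. Moreover, almost every orbit visits every scatterer, so some subcurve of $W$ makes the displacement required in (b).

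These conclusions concern finitely many nongrazing collisions, so they persist under small changes of $(Q,W,W')$, with the $C^1$ topology on curves. A probability pair with $Z\leq Z_0$ has density at least $1$ on an interval of length $c(Z_0)$. Tables with two such curves at distance at most $K'$ form a compact set modulo shifts. This gives uniform $n$ and $M$.
\end{proof}

\section{The proof}\label{sec:proof}

Sections~\ref{sec:gradient} and~\ref{sec:ohm} concern the static map of an arbitrary $Q\in\bK$, and all estimates in them are uniform in $Q$. Section~\ref{sec:down} applies them to $Q^+$. The motion of the scatterers returns in Section~\ref{sec:cycle}.

\subsection{The current controls the gradient}\label{sec:gradient}
Fix an interval of labels $I=(a,b)$, put $\ell=b-a$, and let $\cT=\min\{n\geq0:i_n\notin I\}$. Call $f$ \emph{regular} if, for each choice of the current and next scatterers, it is a Lipschitz function of $(\omega,\theta,\omega_1)$. Let $\|f\|$ be the maximum of its supremum norm and these Lipschitz constants. For a regular $f$ and a number $g_+$, consider
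\[
g=\sum_{n<\cT}f\circ F^n+g_+1\{i_\cT\geq b\}.
\]
Write $g(\nu)=\int g\,\rd\nu$ and $g_k=g(\mu_k)/|\mu_k|$. Define the local oscillations
\[
\Theta_k=\sup_\nu\frac{|g(\nu)-g_k|}{Z(\nu)^{1/2}},\qquad\Theta=\sup_k\Theta_k,\qquad\bar\Theta=\Theta+\|f\|,
\]
where $\nu$ ranges over the probability pairs with labels within $K_1$ of $k$. By Lemmas~\ref{lem:growth} and~\ref{lem:doeblin}(b), after $O(\log Z)$ steps the mass remaining in $I$ decays exponentially, at a rate depending on $\ell$. So $\Theta<\infty$.

Directly from the definition, $|g_{k+1}-g_k|\leq C\Theta$. Splitting a signed density $\rho$ on a curve near $k$ into its positive and negative parts, we also get
\begin{equation}\label{eq:signed}
\Bigl|g(\rho\,\rd\omega)-g_k\int\rho\Bigr|\leq\Theta_k\,(\|\rho\|_1\var\rho)^{1/2}.
\end{equation}
For the chain $(\nu_n)$, put $G_n=g(\nu_n)$. For a probability pair $\nu$ and $m\geq1$, put
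\[
\Err_m(\nu)=m\|f\|+\lambda^{m/2}\Theta Z(\nu)+\Bigl(m\,\rE_\nu\sum_{n<m\wedge\cT}(G_{n+1}-G_n)^2\Bigr)^{1/2}.
\]

\begin{lem}\label{lem:basic}
Let $\nu$ be a probability pair with label $k$.
\begin{enumerate}
\item[(a)] $|g(\nu)-g_k|\leq C\bar\Theta\log Z(\nu)$.
\item[(b)] If $\tilde\nu$ has the same density on a curve at distance $d$, then $|g(\nu)-g(\tilde\nu)|\leq C\bar\Theta\sqrt d\,Z(\nu)$.
\item[(c)] If $\sup|w|+\var w\leq M$, then $|g(w\nu)-\nu(w)g(\nu)|\leq CM\Err_m(\nu)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Run $C\log Z(\nu)$ steps, stopping on exit. The label changes by $O(\log Z(\nu))$, and the part still in $I$ is a family with $Z\leq C$.

(b) We may assume that $d$ is small. Use the paired families from the proof of Corollary~\ref{cor:couple}. Drop the pairs that have left $I$, since $g$ has the same value on both members. At step $m$, consider two paired curves with density $\rho$. Their integrals of $f$ differ by at most $C\|f\|\lambda^md\var\rho$. The correction that restores a common density on their images is a signed family of total mass zero. Its $L^1$ norm is at most $C\lambda^md\var\rho$, and its variation at most $C\var\rho$. By \eqref{eq:signed}, it contributes at most $C\Theta(\lambda^md)^{1/2}\var\rho$. Sum over the curves and over $m$. The remainder tends to zero by \eqref{eq:signed}, because the mass left in $I$ does.

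(c) Run $m\wedge\cT$ steps. The terms involving $f$ contribute $O(Mm\|f\|)$. On the pieces that have left $I$, the function $g$ is constant. On each remaining piece, replace $w$ by its mean. The preimages of these pieces have length at most $\lambda^m$. So the errors have mass zero on each piece, total $L^1$ norm at most $M\lambda^mZ(\nu)$, and total variation at most $CMZ(\nu)$. By \eqref{eq:signed} and the Cauchy--Schwarz inequality, they contribute $O(M\lambda^{m/2}\Theta Z(\nu))$. What is left is $\rE[wG_{m\wedge\cT}]-\nu(w)G_0$, which is bounded by $M$ times the last term of $\Err_m$.
\end{proof}

Now run the chain, without stopping, from the infinite family $\mu$. At each step the pairs form a decomposition of $\mu$. By \eqref{eq:weights} with $\chi_n=e^{-c|i_n-k|}$, we have $\rE[Z_n;i_n=k]\leq C$ for all $n$ and $k$. Let $\langle X_n\rangle$ denote a fixed Banach limit of $\rE X_n$. Let $s_k=1\{i_{n+1}>k\}-1\{i_n>k\}$, and note that $\langle s_k\rangle=0$ by time reversal. Define the \emph{current}, the flux of the square, and the \emph{energy} by
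\[
J_k=\langle G_{n+1}s_k\rangle,\qquad
q_k=\langle(G_{n+1}-g_k)^2s_k\rangle,\qquad
\cE_k=\langle(G_{n+1}-G_n)^2;\,i_n=k\rangle,
\]
with $\cE_k=0$ for $k\notin I$. Then $|J_k|\leq C\Theta_k$ and $|q_k|\leq C\Theta_k^2$.

We have $s_k-s_{k-1}=1\{i_n=k\}-1\{i_{n+1}=k\}$. When $i_n\in I$, the conditional mean of $G_{n+1}-G_n$ is $-\nu_n(f)$. For $k\in I$, it follows that
\begin{equation}\label{eq:current}
J_k-J_{k-1}=-\mu_k(f),
\end{equation}
and that $\langle(G_{n+1}-g_k)^2(s_k-s_{k-1})\rangle=\cE_k+O(\Theta\|f\|)$. Expanding the square around $g_{k-1}$ in the term containing $s_{k-1}$, we obtain
\begin{equation}\label{eq:energy}
\cE_k=q_k-q_{k-1}+2(g_k-g_{k-1})J_{k-1}+O(\Theta\|f\|).
\end{equation}
Since $g$ is constant on each side of $I$, we have $\langle(G_{n+1}-g_a)^2s_a\rangle\geq0$ and $\langle(G_{n+1}-g_b)^2s_{b-1}\rangle\leq0$. In other words,
\begin{equation}\label{eq:ends}
q_a\geq0,\qquad q_{b-1}\leq2(g_b-g_{b-1})J_{b-1}.
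\end{equation}

The next lemma is a Poincar\'e inequality.

\begin{lem}\label{lem:poincare}
For every $\eta>0$ there are $n_\eta$ and $C_\eta$ such that, for $\ell\geq n_\eta$ and all $k$,
\[
\Theta_k\leq\eta\Theta+C_\eta\|f\|+C_\eta\Bigl(\sum_{|j-k|\leq n_\eta}\cE_j\Bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
Subtract a constant from $g$ so that $g_k=0$. Let $\mathcal U$ be the part of $\cM$ with labels within $2K_1$ of $k$. By Lemma~\ref{lem:basic}(a), pairs with large $Z$ satisfy $|g(\nu)|\leq\eta\bar\Theta Z(\nu)^{1/2}$. Let $\nu$ be one of the other pairs in the definition of $\Theta_k$, so that $Z(\nu)$ is bounded in terms of $\eta$.

\emph{Step 1: smoothing.} There is a function $w$ on $\mathcal U$, with $C^1$ norm at most $M=M(\eta)$, such that
\[
|g(\nu)-g(w\mu)|\leq\eta\bar\Theta+\|f\|.
\]
If $\nu$ lies outside $I$, take $w$ constant on its scatterer. Otherwise, replace $\nu$ by $F\nu$, remove a thin neighborhood of the grazing collisions, and average over small translations in $(\omega,\theta)$ with a smooth kernel. The removed mass is small because $\dot\varphi_1\geq1/3$. The translates are standard because of the room to spare in Lemma~\ref{lem:curves}. The errors are bounded by \eqref{eq:signed} and Lemma~\ref{lem:basic}(b).

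\emph{Step 2: a decomposition with small energy.} Fix $m$, and let $\cE$ be the sum of $\cE_j$ over $|j-k|\leq K_1(m+2)$. A Banach limit is at least the infimum of the sequence. So a suitable step of the chain gives a decomposition $\mu|_{\mathcal U}=\int\nu_y\,\rd y$ into probability pairs with
\[
\int Z(\nu_y)\,\rd y\leq C,\qquad
\int\Err_m(\nu_y)\,\rd y\leq\mathsf e:=C\lambda^{m/2}\Theta+C_m(\|f\|+\cE^{1/2}).
\]
Since $g_k=0$, Lemma~\ref{lem:basic}(c) yields
\[
|g(w\mu)|\leq CM\Bigl(\mathsf e+\iint|g(\nu_y)-g(\nu_{y'})|\,\rd y\,\rd y'\Bigr).
\]

\emph{Step 3: comparing the pairs.} Let $\delta=\eta/M$ and $Z_0=\delta^{-2}$. The pairs with $Z>Z_0$ contribute $O(\delta\Theta)$ to the double integral. To two other pairs apply Lemma~\ref{lem:doeblin}(a), which involves at most $n$ steps. If $k$ is farther than $K_1(n+3)$ from both $a$ and $b$, the orbits do not cross the boundary of $I$ in that time. Then Lemma~\ref{lem:basic}(b) and (c) give
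\[
|g(\nu_y)-g(\nu_{y'})|\leq C\delta\bar\Theta+C_\delta\bigl(\Err_m(\nu_y)+\Err_m(\nu_{y'})\bigr).
\]
Otherwise, use Lemma~\ref{lem:doeblin}(b) to send a part of each pair through the nearer end of $I$ in at most $n'=n'(\delta)$ steps. If $\ell$ is large, it cannot reach the other end first. By Lemma~\ref{lem:basic}(c), both values of $g$ are then close to the same boundary value, and the same bound follows.

Altogether, $|g(\nu)|\leq C\eta\bar\Theta+\|f\|+C_\eta\mathsf e$, with $C_\eta$ independent of $m$. Take $m$ large and rename $\eta$.
\end{proof}

\begin{prop}\label{prop:gradient}
There is $\ell_1$ such that, for $\ell\geq\ell_1$,
\[
\Theta\leq CJ,\qquad\text{where}\quad J=\|f\|+\max_{a\leq k<b}|J_k| .
\]
\end{prop}

\begin{proof}
Fix $k_0$, and let $n_1,C_*$ be the constants of Lemma~\ref{lem:poincare} for $\eta=1/4$. Now choose $\eta$ small in terms of $C_*$, and then $m$ large in terms of $\eta$. Summing \eqref{eq:energy} shows that the energy within $2m$ of $k_0$ is at most $C\Theta^2+Cm\Theta J$. Hence there is $k'\in[k_0+n_1,k_0+m]$ such that the energy within $n_\eta$ of $k'$ is at most $Cn_\eta(\Theta^2/m+\Theta J)$. By Lemma~\ref{lem:poincare},
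\[
\Theta_{k'}^2\leq C\eta^2\Theta^2+C'(\Theta J+J^2),
\]
where $C'$ depends on $\eta$ and $m$. Choose $k''<k_0-n_1$ on the left in the same way.

Sum \eqref{eq:energy} again, now from $k''$ to $k'$. Use $|q_k|\leq C\Theta_k^2$ at these two points, or \eqref{eq:ends} if the sum is cut off by an end of $I$. This shows that the energy within $n_1$ of $k_0$ is at most $C\eta^2\Theta^2+C'(\Theta J+J^2)$. A second application of Lemma~\ref{lem:poincare} gives $\Theta_{k_0}\leq\frac12\Theta+C'(\sqrt{\Theta J}+J)$. Take the supremum over $k_0$, and recall that $\Theta<\infty$.
\end{proof}

\subsection{Resistances}\label{sec:ohm}
Define the \emph{resistance} $R(a,b)=1/\Phi(a,b)$, and put
\[
\Gamma(k,j)=\frac{R(a,j\wedge k)\,R(j\vee k,b)}{R(a,b)},\qquad j,k\in I .
\]

\begin{prop}\label{prop:ohm}
Let $\ell=b-a$ be large and $j,k\in I$. Let $\nu$ be a probability pair with label $k$, and put $\Lambda=\log(\ell Z(\nu))$.
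\begin{enumerate}
\item[(a)] $c\ell\leq R(a,b)\leq C\ell$, and $R(a,k)+R(k,b)=R(a,b)+O(\log\ell)$.
\item[(b)] $R(a,b)\,\nu(i_\cT\geq b)=R(a,k)+O(\Lambda)$.
\item[(c)] If $f$ is regular and supported in $\cM_j$, then
\[
\rE_\nu\sum_{n<\cT}f\circ F^n=\Gamma(k,j)\,\mu(f)+O(\Lambda\|f\|).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Take first $f=0$ and $g_+=1$. By \eqref{eq:current}, $J_k=J_a=\Phi$, where $\Phi=\Phi(a,b)$. So $\Theta\leq C\Phi$, and $1=g_b-g_a\leq C\ell\Phi$. Conversely, \eqref{eq:energy} and \eqref{eq:ends} give $\sum\cE_k\leq2\Phi$. We have $\Phi=J_k\leq C\Theta_k$ for each $k\in I$. Lemma~\ref{lem:poincare} with a small $\eta$ therefore shows that the energy near each $k$ is at least $c\Phi^2$. Hence $\ell\Phi^2\leq C\Phi$.

Let $\nu^{\rm in}$ be the image of $\mu$ restricted to $\{i_0\leq a<i_1\}$, and run it until it leaves $(a,k)$. Its successive images are disjoint parts of $\mu$, so the integral of the exit time is $O(\ell)$. The part that leaves on the right has mass $\Phi(a,k)$. Normalize it to a probability family $\nu^*$. Its labels are within $K_1$ of $k$, and $Z(\nu^*)\leq C\ell^2$ by \eqref{eq:stop}. By the definition of the flux, $\Phi=\Phi(a,k)g(\nu^*)$. Lemma~\ref{lem:basic}(a) and Jensen's inequality now give
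\[
R(a,k)/R(a,b)=g_k+O(\Phi\log\ell).
\]
Symmetrically, $R(k,b)/R(a,b)=1-g_k+O(\Phi\log\ell)$. Adding the two relations finishes the proof of (a). The first one and Lemma~\ref{lem:basic}(a) give (b).

Now take $f$ as in (c) and $g_+=0$. Let $S_b$ be the set of points with labels in $(a,b)$ whose backward orbit leaves $(a,b)$ on the left, and define $S_k$ in the same way with $(a,k)$. By the invariance of $\mu$,
\[
J_a=g(\nu^{\rm in})=\int_{S_b}f\,\rd\mu,\qquad
\Phi(a,k)\,g(\nu^*)=\int_{S_b}f\,\rd\mu-\int_{S_k}f\,\rd\mu .
\]
The first identity and \eqref{eq:current} give $J\leq C\|f\|$. Hence $\bar\Theta\leq C\|f\|$, and $g(\nu)=g(\nu^*)+O(\Lambda\|f\|)$.

The function $f\circ\iota$ is Lipschitz along the curves of the family $F\mu$. So $(f\circ\iota)\mu$ is a signed family on $\cM_j$ with variation $O(\|f\|)$. By time reversal and (b),
\[
\int_{S_b}f\,\rd\mu=\mu(f)\Bigl(1-\frac{R(a,j)}{R(a,b)}\Bigr)+O\Bigl(\frac{\|f\|\log\ell}{R(a,b)}\Bigr).
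\]
If $j<k$, the same holds with $k$ in place of $b$ (trivially so if $k-a$ is bounded). If $j\geq k$, the integral over $S_k$ vanishes. Insert these expressions into the second identity, multiply by $R(a,k)$, and use (a).
\end{proof}

Summing (c) over $j$ gives
\begin{equation}\label{eq:exit}
\rE_\nu\cT=\sum_{j\in I}\Gamma(k,j)|\mu_j|+O(\ell\Lambda).
\end{equation}
By (a), the sum is $O(\ell\min(k-a,b-k))$, and it is of order $\ell^2$ when $k$ is the center of $I$. It changes by $O(\ell(|k-k'|+\log\ell))$ when $k$ is replaced by $k'$.

\begin{cor}\label{cor:tails}
Let $\nu$ be a probability family, and let $\ell$ and $n$ be large.
\begin{enumerate}
\item[(a)] If $\log Z(\nu)\leq\ell$, then $\nu(\cT>s\ell^2)\leq Ce^{-cs}$.
\item[(b)] If $\log Z(\nu)\leq n^{1/4}$, then $\nu(\max_{m\leq n}|i_m-i_0|\geq s\sqrt n)\leq Ce^{-cs}+Ce^{-n^{1/4}}$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) By \eqref{eq:exit} and Jensen's inequality, a family with mass at most $1$ and $Z\leq e^\ell$ has $\int\cT\leq C\ell^2$. After $2C\ell^2$ steps, the surviving part has mass at most $1/2$ and $Z\leq e^\ell/2$. Multiply it by $2$ and iterate.

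(b) Consider the successive exits from intervals of length $2\lceil\sqrt n\rceil$ centered at the current label. Outside an event of probability $Ce^{-n^{1/4}}$, we have $\log Z_m\leq3n^{1/4}$ for all $m\leq n$. From such a pair, the exit time has mean at least $cn$ by \eqref{eq:exit}, and second moment at most $Cn^2$ by (a). So it exceeds $cn/2$ with probability at least $c$. The displacement in question requires at least $s/2-1$ exits, of which only a bounded number can be that long.
\end{proof}

\subsection{The downstream table}\label{sec:down}
From now on $V$ is a large speed, and
\[
N=\log^2V,\qquad L=\lceil N^2\rceil .
\]
A probability is \emph{negligible} if it decays faster than any power of $V$. By Lemma~\ref{lem:growth}, if $\log Z_0=O(N)$, then outside an event of negligible probability $\log Z_n=O(N)$ throughout any polynomial number of steps.

\begin{lem}\label{lem:down}
There is $\bar R>0$ such that the following holds in $Q^+$, for all fixed $p$ and $\delta>0$.
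\begin{enumerate}
\item[(a)] Uniformly for $|i|\leq V^p$ and $0<j-i\leq V/\delta$,
\[
R(i,j)=\bar R\,(x_j-x_i)+o(V),\qquad\sum_{i\leq m<j}\mu_m(\tau)=2\pi A\,(x_j-x_i)+o(V).
\]
\item[(b)] Start from a pair with label $|i|\leq V^p$ and $\log Z=O(N)$, at speeds $v+O(1)$, where $v\asymp V$. Let $X(s)$ be the horizontal displacement after time $s$, and put $\cD=v/(2\pi A\bar R)$. Uniformly for $y\geq\delta V$,
\[
\rP\bigl(X(s)>-y-u_+s\text{ for all }s\geq0\bigr)=1-e^{-u_+y/\cD}+o(1).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Divide $(i,j)$ into blocks of a fixed large length $m$. Apply Proposition~\ref{prop:ohm}(a) along a bisection of the set of blocks, and average over the position of the blocks. This gives
\[
R(i,j)=\frac1m\sum_{i\leq k<j}R(k,k+m)+O\Bigl((j-i)\frac{\log m}m+m+\log V\Bigr).
\]
Apply {\bf(A3)} to the continuous functions $R(0,m)$ and $x_1-x_0$, and then let $m\to\infty$. The second formula holds because $\rd\mu\,\rd s$, $0<s<\tau$, is the measure $\rd q\,\rd\omega$ on the free region.

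(b) Fix a small $\eta$, and consider the successive times at which $X$ has changed by $\eta V+O(1)$. By (a) and Proposition~\ref{prop:ohm}(b), each direction has conditional probability $\frac12+o(1)$. By Proposition~\ref{prop:ohm}(c) with $f=\tau1_{\cM_j}$, summed over $j$, each step has conditional mean duration
\[
\frac{2\pi A}{v}\int_{-\eta V}^{\eta V}\frac{\bar R\,(\eta V-|x|)}2\,\rd x\,(1+o(1))=\frac{(\eta V)^2}{2\cD}(1+o(1)).
\]
Its second moment is $O(\eta^4V^2)$ by Corollary~\ref{cor:tails}(a). So the total duration of $O(\eta^{-2})$ steps is within $O(\eta V)$ of its mean value in $L^2$. Let $V\to\infty$ and then $\eta\to0$. By Donsker's theorem, $X(Vs)/V$ is asymptotic in law, on bounded time intervals, to a Brownian motion with variance $2\cD/V$ per unit time.

Next, apply Corollary~\ref{cor:tails}(b) on dyadic time intervals. For any table and any $S\geq1$, it gives
\begin{equation}\label{eq:late}
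\rP\bigl(|X(s)|\geq u_+s/2\text{ for some }s\geq SV\bigr)\leq Ce^{-c\sqrt S}+\text{negligible}.
\end{equation}
The claim now follows from the formula for the probability that a Brownian motion hits a line.
\end{proof}

\subsection{One cycle}\label{sec:cycle}
A collision or a pair with label $i$ and time $t$ is \emph{at the shock} if $|i-k(t)|\leq K_2$. We take $K_2$ so large that a fast particle cannot jump over this zone, and that outside it the next flight is governed by $Q^+$ or $Q^-$.

Away from the shock, the motion in the corresponding frame is static. The speed in that frame is constant, so $v$ changes by $O(1)$ altogether. The change of frame alters $\omega$ by $O(1/v)$ in $C^2$ along a standard curve. By the room to spare in Lemma~\ref{lem:curves}, it maps our pairs to standard ones (cut in two if necessary), and changes $Z$ by a bounded factor.

A \emph{cycle} starts from a pair at the shock, with time $t$. Put $k=k(t)$. The \emph{first phase} of the cycle lasts until the label leaves $(k-L,k+L)$, and the change of speed during it is the \emph{gain}. The \emph{second phase} lasts until the pair is at the shock again, which may never happen.

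\begin{lem}\label{lem:cycle}
Let a cycle start at time $t$ from a pair with speed $v\asymp V$ and $\log Z=O(N)$. There is a number $\Gamma\asymp L$ such that the following holds, for all fixed $p$ and $\eta\in(0,1/3)$.
\begin{enumerate}
\item[(a)] Outside an event of negligible probability, the first phase has at most $L^4$ collisions, and the particle either escapes or completes the cycle within time $2VN^3$. On the exceptional event we redefine the gain and the duration as $0$.
\item[(b)] The expected gain is $\pi(u_--u_+)\Gamma\,(1+o(1))$.
\item[(c)] The probability that the cycle ends in an escape is $O(L/V)$. If $|t|\leq V^p$, it equals $2\pi u_+A\,\Gamma v^{-1}(1+o(1))$.
\item[(d)] The expected duration, with an escape counted as $0$, is $O(LN^3)$. With probability at least $V^{\eta-1}$, the cycle is not completed within time $V^{1-3\eta}$.
\end{enumerate}
\end{lem}

\begin{proof}
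Let $R_-=R(k-L,k)$ and $R_+=R(k,k+L)$ be computed in $Q(t)$, and put
\[
\Gamma=\frac{R_-R_+}{R_-+R_+}.
\]
By locality and Proposition~\ref{prop:ohm}(a), computing $R_+$ in $Q^+$ instead changes it by $O(\log L)$.

\emph{Step 1: the first phase.} After $O(N)$ collisions we have a family with $Z\leq C$, and the label and the speed have changed by $O(N)$. Compare the next $L^3$ collisions with the static map of $Q(t)$, using Corollary~\ref{cor:couple} with $d=0$ and $\ve=CL^3/V$. The coupling fails with probability $O(L^6/V)$. By Corollary~\ref{cor:tails}(a), the static orbit leaves the interval in that time, except with negligible probability. The same comparison can be started anywhere in the interval. So each stretch of $2L^3$ collisions ends the phase with probability at least $1/2$, which proves the first claim in (a). By Proposition~\ref{prop:ohm}(b), the exit is on the right with probability
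\begin{equation}\label{eq:right}
\frac{R_-}{R_-+R_+}\,(1+o(1)).
\end{equation}

\emph{Step 2: the gain.} Put $\bar u_i=u_-$ for $i<k$, and $\bar u_i=u_+$ for $i\geq k$. By \eqref{eq:static}, when the coupling succeeds, the gain differs by $O(N)$ from the sum along the static orbit of
\[
\xi=2u_1\cos\varphi_1-\bar u_{i_1}\cos\omega_1+\bar u_{i_0}\cos\omega,
\]
because the last two terms telescope. Since $\cos\omega_1=\cos\omega+2\cos\varphi_1\cos\theta_1$,
\[
\xi=2(u_1-\bar u_{i_1}\cos\theta_1)\cos\varphi_1+(\bar u_{i_0}-\bar u_{i_1})\cos\omega .
\]
Thus $\xi$ is regular, and it vanishes except at labels within a bounded distance of $k$. The first term has integral zero, because the areas of the scatterers are constant. For the second, choose a smooth function $\zeta$ on the cylinder which equals $0$ near $-\infty$ and on $B_i$, $i<k$, and equals $1$ near $+\infty$ and on $B_i$, $i\geq k$. Then $\bar u_{i_0}-\bar u_{i_1}$ is $u_--u_+$ times the increment of $\zeta$ along the flight. Hence
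\[
\mu(\xi)=(u_--u_+)\iint\cos\omega\;e(\omega)\cdot\nabla\zeta\,\rd\omega\,\rd q=\pi(u_--u_+).
\]
By Proposition~\ref{prop:ohm}(c), the expected gain is $\Gamma\mu(\xi)+O(N)$. This proves (b).

\emph{Step 3: long excursions.} In the frame of $Q^\pm$, the shock moves to the left with speed $u_\pm\geq u_+$. Apply \eqref{eq:late} with $S=N^3$. Except with negligible probability, an upstream excursion ends within time $VN^3$, and a downstream excursion ends within this time or never. This completes the proof of (a).

\emph{Step 4: reaching a macroscopic distance.} Condition on an exit to the right, and count the collisions from there. Fix a small $\delta$, and let $(a,b)=(k-\lceil\delta V\rceil,k+\lceil\delta V\rceil)$ in $Q^+$. Let $n_*$ be the first step at which the pair is at the shock or outside $(a,b)$, and let $\cA=\{i_{n_*}\geq b\}$. The shock recedes by $O(1+n/V)$ labels during $n$ collisions. So, off $\cA$,
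\[
|i_{n_*}-k|\leq C(1+n_*/V).
\]
By \eqref{eq:stop} and \eqref{eq:exit}, $\rE\log Z_{n_*}=O(N)$.

Until $n_*$, the static probability of leaving $(a,b)$ on the right is a martingale along the chain. Evaluate it at steps $0$ and $n_*$ by Proposition~\ref{prop:ohm}(a),(b). This gives
\[
R_+=\rP(\cA)\,R(k,b)+O(N+\rE n_*/V).
\]
Similarly, $\rE n_*$ is the expected decrease of the static mean exit time between steps $0$ and $n_*$. By \eqref{eq:exit} and the remarks after it,
\[
\rE n_*\leq C\delta V\bigl(L+\delta V\,\rP(\cA)+\rE n_*/V\bigr).
\]
For small $\delta$, the two relations imply
\begin{equation}\label{eq:reach}
\rE n_*\leq C\delta LV,\qquad \rP(\cA)=\frac{R_+}{R(k,b)}\bigl(1+O(\delta)+o(1)\bigr).
\end{equation}
The probability of an escape is at most $\rP(\cA)$ plus that of leaving through $a$ before returning to the shock. The latter event requires $n_*\geq c\delta V^2$, and then, since $|i_{n_*}-k|\geq\delta V$, it has probability at most $C\rE n_*/(\delta V^2)=O(L/V)$. This proves the first claim in (c).

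\emph{Step 5: escaping.} Let $|t|\leq V^p$ and $y_0=x_b-x_k\asymp\delta V$. First consider $\cA$. On this event the distance to the shock at step $n_*$ is $y=y_0+O(1+n_*/V)$, and $y\geq y_0-O(1)$. By \eqref{eq:reach}, the conditional mean of $|y-y_0|$ is $O(\delta^2V)$. By Lemma~\ref{lem:down}(b), the conditional probability of an escape is therefore
\[
\frac{u_+y_0}{\cD}\,(1+O(\delta))+o(1).
\]
Multiply by $\rP(\cA)$, and use $R(k,b)=\bar Ry_0+o(V)$. The result is $2\pi u_+AR_+v^{-1}(1+O(\delta)+o(1))$.

It remains to bound the probability of leaving through $a$ before returning to the shock. This requires that $n_*>n_0:=c\delta V^2$. By Markov's inequality and \eqref{eq:reach}, the event $\{n_*>n_0/2\}$ has probability $O(L/V)$. Given this event, the orbit must stay in $(a,b)$ for a further $n_0/2$ collisions. By Corollary~\ref{cor:tails}(a), this has probability $O(e^{-c/\delta})$, up to a negligible error. The contribution is thus $O(e^{-c/\delta}L/V)$. Multiply by \eqref{eq:right}, and let $V\to\infty$ and then $\delta\to0$. This proves (c).

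\emph{Step 6: durations.} The first phase takes time $O(L^4/V)$. Downstream, the mean time up to $n_*$ is $O(L)$ by \eqref{eq:reach}. The excursion continues beyond $n_*$ with probability $O(L/V)$, and then (a) applies. Upstream, the excursion ends no later than the first visit to a label $\geq k-K_2$. So the same two bounds follow from \eqref{eq:exit} and Proposition~\ref{prop:ohm}(b), applied to the interval $(k-\lceil V\rceil,k-K_2)$ in $Q^-$. This gives the first claim in (d).

Finally, put $l=\lceil V^{1-\eta}\rceil$. By \eqref{eq:right} and Proposition~\ref{prop:ohm}(b), the second phase reaches the label $k+l$ with probability at least $cL/l$. By Corollary~\ref{cor:tails}(b), it does so in fewer than $l^2/N^2$ collisions only with negligible probability. That many collisions take longer than $V^{1-3\eta}$.
\end{proof}

\subsection{Multiplying the speed}
Call a pair with speed $v$ \emph{good} if $\log Z\leq\log^2v$.

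\begin{prop}\label{prop:double}
Fix $s>1$, $p$ and $\eta>0$. Start from a good pair at the shock, with speed $V$ and time $t$. Let $\cS$ be the event that some cycle starts with speed at least $sV$, and stop when this first happens.
\begin{enumerate}
\item[(a)] Outside an event of negligible probability, either $\cS$ occurs or the particle escapes. The speed stays below $sV+V^{2/3}$, and never falls more than $V^{2/3}$ below its running maximum. On $\cS$, the final pair is good, and its time is later than $t+V^{1-\eta}$.
\item[(b)] If $|t|\leq V^p$, then $\rP(\cS)=s^{-\alpha}+o(1)$. For all $t$, $\rP(\cS)\geq c(s)>0$.
\item[(c)] The probability that $\cS$ occurs later than $t+V^{1+\eta}$ is $o(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $v_j$ be the speed at the start of the $j$th cycle. Stop also if $v_j<V/2$, if the cycle starts with $\log Z>2N$, or if the exceptional event of Lemma~\ref{lem:cycle}(a) occurs. The last two possibilities have negligible probability within $V$ cycles.

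The gains are $O(L^4)$, and their conditional means are at least $cL$. The second phases change the speed by $O(1)$. By Azuma's inequality, outside a negligible event,
\[
v_{j'}-v_j\geq cL(j'-j)-V^{3/5}
\]
for all $j<j'\leq V$ up to the stopping time. So the speed does not fall as far as $V/2$, and there are $O(V/L)$ cycles.

On $\cS$ there are at least $cV$ collisions. After that many steps $\rE Z_n\leq C$, so the final pair is good, except with negligible probability. There are also at least $cV/L^4$ cycles. By Lemma~\ref{lem:cycle}(d), applied with $\eta/3$, the probability that all of them are shorter than $V^{1-\eta}$ is negligible. This proves (a). By the same lemma, the expected total duration of the completed cycles is $O(VN^3)$, which proves (c).

Put $v_{j+1}=0$ after an escape. If $|t|\leq V^p$, all cycles start at times polynomial in $V$. By Lemma~\ref{lem:cycle}(b),(c) and the definition of $\alpha$, for every $\alpha'>0$ the conditional mean of $v_{j+1}^{\alpha'}$ is
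\[
v_j^{\alpha'}\Bigl(1+\frac{\pi(u_--u_+)\Gamma_j}{v_j}\,\bigl(\alpha'-\alpha+o(1)\bigr)\Bigr).
\]
So $v_j^{\alpha'}$ is a supermartingale for $\alpha'<\alpha$, and a submartingale for $\alpha'>\alpha$. By optional stopping, $s^{\alpha'}\rP(\cS)$ is at most $1+o(1)$ in the first case, and at least $1-o(1)$ in the second. Let $\alpha'\to\alpha$. For arbitrary $t$, the bound $O(L/V)$ in Lemma~\ref{lem:cycle}(c) still makes $v_j^{\alpha'}$ a submartingale when $\alpha'$ is large. This proves (b).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pareto}}
By approximation in $L^1$, we may assume that the initial density is smooth and supported away from the grazing collisions. The curves on which $\theta$, $t$ and $v$ are constant then make it a family at the shock with bounded $Z$. Its pairs are good, except with negligible probability.

Fix $S>s>1$, and apply Proposition~\ref{prop:double} with the factor $S$. With probability $1-S^{-\alpha}+o(1)$, the particle escapes before a cycle starts with speed $SV$. In that case $v_\infty$ is within $O(V^{2/3})$ of the largest speed at the start of a cycle. Applying the proposition also with factors close to $s$, we find that the escape occurs at this stage with $v_\infty>sV$ with probability $s^{-\alpha}-S^{-\alpha}+o(1)$. Let $S\to\infty$. The case $s=1$ follows by monotonicity. \qed

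\subsection{Proof of Theorem~\ref{thm:spectrum}}
Let $V=T^\beta$, fix a small $\eta\in(0,\beta)$, and put $V_0=T^\eta$.

\emph{Upper bounds.} The speed of a fast particle changes by $O(1)$ from one collision at the shock to the next. So every particle counted in $\cN(T,V)$ has a collision at the shock during $[0,T]$. At the first one its speed is within $O(1)$ of the initial speed, if the latter is large. By \eqref{eq:flux}, the particles with $v(0)\geq V_0/2$ thus contribute $O(Te^{-cV_0^2})$.

Each of the other particles has a collision at the shock during $[0,T]$ with speed in $[V_0,V_0+C]$, after which its speed exceeds $V$ by time $T$. The density of the gas is at most $1$. So the mass of these particles is at most the flux \eqref{eq:flux} of such collisions. No information on the motion at low speeds is needed here.

The flux of all collisions at the shock in this range of times and speeds is $O(TV_0^2)$. After normalization it is a family with $Z\leq C$. Apply Proposition~\ref{prop:double} repeatedly, with $s=2$ and $p=2/\eta$. All speeds involved are at least $V_0$, so the exceptional probabilities decay faster than any power of $T$. To exceed $V$, the speed must double $\log_2(V/V_0)-O(1)$ times, and each doubling has conditional probability $2^{-\alpha}+o(1)$. Hence
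\[
\cN(T,V)\leq CTV_0^2\,(V/V_0)^{-\alpha+o(1)}.
\]
Since $\eta$ is arbitrary, this is the upper bound in (1). If $\beta>1$ and $\eta$ is small, then by Proposition~\ref{prop:double}(a) the last doubling alone takes longer than $T$, outside the exceptional events. This proves (2).

\emph{Lower bound.} Let $\beta(1+\eta)<1$, and let $V_1$ be a large constant. Consider the particles that leave the scatterers with labels in $[-cT,-K_2-C]$ during the time interval $[-c/V_1,0]$, with speeds in $[V_1,V_1+1]$. For small $c$ they are still in flight at time $0$. Their Lebesgue measure is of order $TV_1$, and by \eqref{eq:flux} it is a family with $Z\leq CTV_1$. The density of the gas on them is bounded below by a positive constant depending on $V_1$. By Corollary~\ref{cor:tails}(b) in $Q^-$, at least half of them reach the shock by time $T/2$.

Let $\chi_n=e^{-c|i_n-k(t_n)|}$, where $t_n$ is the time of the $n$th pair, up to the arrival at the shock or to time $T/2$, and let $\chi_n=0$ afterwards. The speeds stay within $O(1)$ of $V_1$, so the invariance of \eqref{eq:flux} gives $\sum_n\int\chi_n\leq CTV_1^2$. Summing \eqref{eq:weights}, we find that the family of arrivals has $Z\leq CTV_1^2$. Half of its mass therefore lies on pairs with $Z\leq CV_1$, and these are good if $V_1$ is large.

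Now double the speed repeatedly until it exceeds $2V$. Require each doubling from a speed $v$ to take time at most $v^{1+\eta}$ and to end in a good pair. By Proposition~\ref{prop:double}, the conditional probability of success is at least $c$ for $v\leq V_0$, and is $2^{-\alpha}+o(1)$ for $v>V_0$. The total time needed is $O(V^{1+\eta})<T/2$. Afterwards, by Proposition~\ref{prop:double}(a) applied on all higher scales, the speed stays above $V$ forever with probability $1-o(1)$. Hence
\[
\cN(T,V)\geq c(V_1)\,T\,V_0^{-C}\,V^{-\alpha+o(1)}.
\]
Letting $\eta\to0$ completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{ALS} W.~I. Axford, E. Leer, G. Skadron, The acceleration of cosmic rays by shock waves, Proc. 15th Int. Cosmic Ray Conf. 11 (1977), 132--137.
\bibitem{Be} A.~R. Bell, The acceleration of cosmic rays in shock fronts I, Mon. Not. R. Astron. Soc. 182 (1978), 147--156.
\bibitem{BM} M. Bialy, A.~E. Mironov, Angular billiard and algebraic Birkhoff conjecture, Adv. Math. 313 (2017), 102--126.
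\bibitem{BO} R.~D. Blandford, J.~P. Ostriker, Particle acceleration by astrophysical shocks, Astrophys. J. 221 (1978), L29--L32.
\bibitem{BS} L.~A. Bunimovich, Ya.~G. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, Comm. Math. Phys. 78 (1981), 479--497.
\bibitem{CL} G. Canestrari, M. Lenci, K-mixing for aperiodic Lorentz gases, arXiv:2607.24498.
\bibitem{CD1} N. Chernov, D. Dolgopyat, Brownian Brownian motion I, Mem. Amer. Math. Soc. 198 (2009), no. 927.
\bibitem{CD2} N. Chernov, D. Dolgopyat, The Galton board: limit theorems and recurrence, J. Amer. Math. Soc. 22 (2009), 821--858.
\bibitem{CM} N. Chernov, R. Markarian, Chaotic Billiards, Amer. Math. Soc., 2006.
\bibitem{CLS} G. Cristadoro, M. Lenci, M. Seri, Recurrence for quenched random Lorentz tubes, Chaos 20 (2010), 023115.
\bibitem{DL1} M.~F. Demers, C. Liverani, Projective cones for sequential dispersing billiards, Comm. Math. Phys. 401 (2023), 841--923.
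\bibitem{DL2} M.~F. Demers, C. Liverani, Recent progress in the application of transfer operators to dispersing billiards, arXiv:2606.10155.
\bibitem{DD} J. De Simoi, D. Dolgopyat, Dispersing Fermi--Ulam models, arXiv:2003.00053.
\bibitem{DN} D. Dolgopyat, P. N\'andori, Nonequilibrium density profiles in Lorentz tubes with thermostated boundaries, Comm. Pure Appl. Math. 69 (2016), 649--692.
\bibitem{DSV} D. Dolgopyat, D. Sz\'asz, T. Varj\'u, Limit theorems for locally perturbed planar Lorentz processes, Duke Math. J. 148 (2009), 459--499.
\bibitem{Dr} L.~O'C. Drury, An introduction to the theory of diffusive shock acceleration of energetic particles in tenuous plasmas, Rep. Prog. Phys. 46 (1983), 973--1027.
\bibitem{Fe} E. Fermi, On the origin of the cosmic radiation, Phys. Rev. 75 (1949), 1169--1174.
\bibitem{GRT} V. Gelfreich, V. Rom-Kedar, D. Turaev, Fermi acceleration and adiabatic invariants for non-autonomous billiards, Chaos 22 (2012), 033116.
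\bibitem{GT} V. Gelfreich, D. Turaev, Fermi acceleration in non-autonomous billiards, J. Phys. A 41 (2008), 212003.
\bibitem{KZ} D. Karagulyan, J. Zhou, Exponential Fermi acceleration in a switching billiard, arXiv:2110.11530.
\bibitem{KT} G. Kozma, B. T\'oth, Central limit theorem for random walks in doubly stochastic random environment: $H_{-1}$ suffices, Ann. Probab. 45 (2017), 4307--4347.
\bibitem{Kr} G.~F. Krymskii, A regular mechanism for the acceleration of charged particles on the front of a shock wave, Dokl. Akad. Nauk SSSR 234 (1977), 1306--1308.
\bibitem{LY} A. Lasota, J.~A. Yorke, On the existence of invariant measures for piecewise monotonic transformations, Trans. Amer. Math. Soc. 186 (1973), 481--488.
\bibitem{Le} M. Lenci, Aperiodic Lorentz gas: recurrence and ergodicity, Ergodic Theory Dynam. Systems 23 (2003), 869--883.
\bibitem{St} M. Stenlund, A vector-valued almost sure invariance principle for Sinai billiards with random scatterers, Comm. Math. Phys. 325 (2014), 879--916.
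\bibitem{SYZ} M. Stenlund, L.-S. Young, H. Zhang, Dispersing billiards with moving scatterers, Comm. Math. Phys. 322 (2013), 909--955.
\end{thebibliography}

\end{document}
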